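# Breaking Hua's bound for the sixth moment of cubic Weyl sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $x_1^3+x_2^3+x_3^3=x_4^3+x_5^3+x_6^3$ has $O(N^{7/2-1/520+\varepsilon})$ solutions in $[1,N]^6$. This improves unconditionally the exponent $7/2$ that follows from Hua's lemma of 1938. The proof is elementary and applies to every integer polynomial of degree at least three. We deduce a power-saving error term for sums of eight cubes, and the Hardy–Littlewood asymptotic formula for sums of one square and five cubes.

## 1. Introduction

Write $e(x)=e^{2\pi ix}$. For $\varphi\in\mathbb Z[x]$ of degree at least three, put
$$T_\varphi(N)=\int_0^1\Big|\sum_{1\le x\le N}e(\alpha\varphi(x))\Big|^6d\alpha .$$
Hua [8] bounded the fourth and eighth moments by $N^{2+\varepsilon}$ and $N^{5+\varepsilon}$. Cauchy–Schwarz then gives $T_\varphi(N)\ll N^{7/2+\varepsilon}$.

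For cubes the conjectured exponent is $3$. Hooley [6, 7] and Heath-Brown [5] obtained $N^{3+\varepsilon}$ assuming analytic continuation and the Riemann hypothesis for certain Hasse–Weil $L$-functions; see also Wang [16]. Unconditionally, to our knowledge, Hua's bound has been improved only by powers of $\log N$ (Vaughan [13, 15], Boklan [1]). The determinant method gives power savings when the degree is large; see Browning and Heath-Brown [2].

**Theorem 1.** *For every $\varphi\in\mathbb Z[x]$ of degree at least three and every $\varepsilon>0$,*
$$T_\varphi(N)\ll_{\varphi,\varepsilon}N^{7/2-1/520+\varepsilon}.$$

Let $\nu_8(n)$ count representations of $n$ as a sum of eight positive cubes. Vaughan [13] proved the asymptotic formula for $\nu_8(n)$, and Boklan [1] sharpened the error term. These results save only powers of $\log n$.

**Theorem 2.** *With $\mathfrak S_8(n)$ the usual singular series,*
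$$\nu_8(n)=\frac{\Gamma(4/3)^8}{\Gamma(8/3)}\,\mathfrak S_8(n)\,n^{5/3}+O_\varepsilon\big(n^{5/3-1/1560+\varepsilon}\big).$$

Let $\nu(n)$ count solutions of $n=y^2+x_1^3+\dots+x_5^3$ in positive integers. Watson [17] proved that $\nu(n)>0$ for large $n$, and Vaughan [14] proved that $\nu(n)\gg n^{7/6}$. The asymptotic formula was known for one square and six cubes (Sinnadurai [11]). We prove it for five. Put $S_k(q,a)=\sum_{x\bmod q}e(ax^k/q)$.

**Theorem 3.** *There is an absolute constant $\delta>0$ such that*
$$\nu(n)=\frac{\Gamma(3/2)\Gamma(4/3)^5}{\Gamma(13/6)}\,\mathfrak S(n)\,n^{7/6}+O(n^{7/6-\delta}),$$
*where*
$$\mathfrak S(n)=\sum_{q\ge1}\ \sum_{\substack{a\bmod q\\(a,q)=1}}q^{-6}S_2(q,a)S_3(q,a)^5e(-an/q).$$

The series converges absolutely and uniformly. Vaughan's lower bound then shows that $\mathfrak S(n)\asymp1$ for large $n$.

Theorem 1 uses no arithmetic beyond the divisor bound. Theorem 2 also uses standard major arc estimates. Theorem 3 needs in addition a result from a preprint of Fouvry, Kowalski, Michel and Sawin [3], stated in Section 6. We have not optimized the exponents.

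### Method

Lai and Wu [10] recently beat the interpolation bound for $L^8$ restriction to the curve $(n,n^3)$. They show that near-equality in Hölder's inequality produces a small, highly structured set of chords, which divisibility then rules out. We follow this strategy. Our arithmetic input, Lemma 4, adapts their count of common neighbours in a chord graph [10, §3].

Lai and Wu extract structure with the Balog–Szemerédi–Gowers theorem. In our problem the additive energy is too small for that, and we use positive semidefiniteness instead.

Here is an outline. Join two integers when their difference is a difference of two values of $\varphi$. If Hua's bound were sharp, about $N^3$ common neighbourhoods $X_t$, each of size about $N$, would span dense subgraphs. Positivity then produces about $N^4$ special quadruples in each $X_t$, so about $N^7$ in all. However, the chord estimate shows that there are at most $N^{19/4}$ special quadruples up to translation, and that a typical one is counted at most $N^2$ times. This is a contradiction, since $19/4+2<7$.

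**Notation.** We write $A\lesssim B$ if $A\ll_\varepsilon N^\varepsilon B$ for every $\varepsilon>0$. Norms and inner products on $\mathbb Z$ use counting measure. Throughout, $N$ is large.

## 2. The chord graph

In Sections 2–4, $N$ is an integer and constants may depend on $\varphi$. Replacing $\varphi$ by $\pm\varphi(x+x_0)$ changes the modulus of the Weyl sum by $O(1)$. We may therefore assume that $\varphi$ is strictly increasing and strictly convex on $[1,\infty)$.

For $h\ne0$ and $1\le b,b+h\le N$, put $\Delta_h(b)=\varphi(b+h)-\varphi(b)$. This is divisible by $h$ and strictly monotone in $b$.

Let $C=\{\varphi(1),\dots,\varphi(N)\}$ and $c=1_C$. Let $r(n)$ be the number of ways to write $n$ as a difference of two elements of $C$. Then $r(0)=N$, and the divisor bound gives $r(n)\lesssim1$ for $n\ne0$.

Put $D=(C-C)\setminus\{0\}$, so $|D|\le N^2$. Write $x\sim y$ if $x-y\in D$. For finite $X,Y\subset\mathbb Z$, define
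$$\deg_X(z)=\#\{x\in X:x\sim z\},\qquad E(X,Y)=\sum_{y\in Y}\deg_X(y).$$

**Lemma 4.** *For each finite $X$ there is a function $G\ge0$ with $\deg_X\le 2N+G$ and $\|G\|_2^2\lesssim N|X|^2$.*

*Proof.* For $0<|h|<N$, let $j_h(z)$ be the number of $b$ with $z+\Delta_h(b)\in X$. The sum $\sum_{h,z}j_h(z)(j_h(z)-1)$ counts solutions of
$$x'-x=\Delta_h(b+w)-\Delta_h(b),\qquad x,x'\in X,\quad w\neq0 .$$
The right side is nonzero, has size $N^{O(1)}$, and is divisible by both $h$ and $w$. For fixed $h,w$ it is a polynomial in $b$ of degree $\deg\varphi-2\ge1$. Hence each pair $(x,x')$ gives $\lesssim1$ solutions, and the sum is $\lesssim|X|^2$.

We have $\deg_X\le\sum_hj_h$, and $j\le1+\sqrt{j(j-1)}$ for integers $j\ge0$. By Cauchy–Schwarz we may take $G^2=2N\sum_hj_h(j_h-1)$. ∎

**Lemma 5.** *For all finite $X,Y\subset\mathbb Z$,*
$$\|\deg_X\|_2^2\lesssim N^3|X|+N|X|^2,\tag{1}$$
$$\|1_X*c\|_2^2\lesssim N|X|+\min\big(|X|^2,\ N^{1/2}|X|^{3/2}\big),\tag{2}$$
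$$E(X,Y)\lesssim N^{1/2}(|X|+N)^{3/4}(|Y|+N)^{3/4},\tag{3}$$
$$\|\deg_X\|_4^4\lesssim N^3|X|^2+N|X|^4.\tag{4}$$

*Proof.* Lemma 4 gives $\deg_X^2\le4N\deg_X+4G^2$. Since $\|\deg_X\|_1\le N^2|X|$, this proves (1).

Lemma 4 also gives $E(X,X)\le2N|X|+|X|^{1/2}\|G\|_2$, and trivially $E(X,X)\le|X|^2$. This proves (2), because
$$\|1_X*c\|_2^2=\sum_{x,x'\in X}r(x-x')\lesssim N|X|+E(X,X).$$

Next,
$$E(X,Y)\le\langle1_X*c,\,1_Y*c\rangle\le\|1_X*c\|_2\,\|1_Y*c\|_2,\tag{5}$$
so (3) follows from (2).

For (4), let $W=\{z:\deg_X(z)\ge\ell\}$ be nonempty, where $1\le\ell\le N^2$. If $|W|\le N$, then $\ell^4|W|\le N|X|^4$, because $\ell\le|X|$. If $|W|>N$, then (5) and (2) give
$$\ell|W|\lesssim(N|X|+|X|^2)^{1/2}N^{1/4}|W|^{3/4}.$$
In both cases $\ell^4|W|\lesssim N^3|X|^2+N|X|^4$. Sum over dyadic $\ell$. ∎

Let $X_t=D\cap(t+D)$ be the set of common neighbours of $0$ and $t$. Put $\rho(t)=|X_t|=\deg_D(t)$. This is an even function.

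**Lemma 6.** *We have $\sum\rho\le N^4$, $\ \sum\rho^2\lesssim N^5$ and $\sum\rho^4\lesssim N^8$.*

*Proof.* The first sum is $|D|^2$, and the second bound follows from (1). For the third, a dyadic decomposition into level sets shows that it suffices to prove
$$\sum_{t\in W}\rho(t)\lesssim N^2|W|^{3/4}$$
for every finite $W$. For $|W|\ge N$ this follows from (3).

Suppose $|W|<N$. Since $r*c\lesssim Nc+\deg_C$, (4) gives $\|r*c\|_4\lesssim N^{5/4}$. The function $1_W*c$ is integer valued, so (2) gives
$$\sum(1_W*c)^{4/3}\le\sum(1_W*c)^2\lesssim N|W|.$$
By Hölder's inequality,
$$\sum_{t\in W}\rho(t)\le\langle r*r,1_W\rangle=\langle r*c,\,1_W*c\rangle\lesssim N^{5/4}(N|W|)^{3/4}.\qquad∎$$

Counting closed walks of length four up to translation gives, for any function $\Phi$,
$$\sum_t\ \sum_{x,x'\in X_t}\Phi(x-x')=\sum_n\Phi(n)\rho(n)^2.\tag{6}$$

## 3. An upper bound for quadruples

Set
$$\theta=N^{-1/520},\qquad\gamma=\theta^{15},\qquad L=\theta^{-17}.$$
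Put $R=N^{-3/2}\rho$, and split it as $R=R_1+R_2$ with $R_1=R\,1_{\{R\le L\}}$. For $\mathbf x=(x_0,x_1,x_2,x_3)\in\mathbb Z^4$, define
$$\Pi(\mathbf x)=1_{\{x_0\sim x_1,\ x_0\sim x_2,\ x_0\sim x_3\}}\,R_1(x_1-x_2)R_1(x_1-x_3)R_1(x_2-x_3).$$
Let $\sum'$ denote summation over $\mathbb Z^4$ modulo simultaneous translation.

**Lemma 7.** $\sum'\Pi(\mathbf x)^3\lesssim L^5N^{19/4}$.

*Proof.* The support of $R_1$ is covered by $O(\log N)$ symmetric sets $P_u=\{n:u/2<R(n)\le u\}$ with $u\le L$. Lemma 6 and (1) give
$$|P_u|\lesssim N^2\min(u^{-2},u^{-4}),\qquad\|\deg_{P_u}\|_2^2\lesssim N^5u^{-4}.\tag{7}$$

Fix $u_1,u_2,u_3$. Let $M$ be the number of classes $\mathbf x$ in the support of $\Pi$ with
$$x_2-x_1\in P_{u_1},\qquad x_3-x_1\in P_{u_2},\qquad x_3-x_2\in P_{u_3}.$$
Taking $x_1=0$ and $x_2=s$, we get
$$M\le\sum_{s\in P_{u_1}}E(X_s,Y_s),\qquad Y_s=P_{u_2}\cap(s+P_{u_3}).$$

For any finite sets $A,B$ we have $\sum_{a\in A,b\in B}\rho(a-b)=\langle\deg_A,\deg_B\rangle$. So (7) gives
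$$\sum_{s\in P_{u_1}}|Y_s|\le\frac{2}{u_1N^{3/2}}\langle\deg_{P_{u_2}},\deg_{P_{u_3}}\rangle\lesssim N^{7/2}u_1^{-1}(u_2u_3)^{-2}.$$
Also $|X_s|\le LN^{3/2}$ for $s\in P_{u_1}$. By (3), Hölder's inequality and (7),
$$\begin{aligned}M&\lesssim N^{1/2}(LN^{3/2})^{3/4}\Big(|P_{u_1}|^{1/4}\Big(\sum_{s\in P_{u_1}}|Y_s|\Big)^{3/4}+|P_{u_1}|N^{3/4}\Big)\\&\lesssim L^{3/4}\Big(N^{19/4}u_1^{-7/4}(u_2u_3)^{-3/2}+N^{35/8}u_1^{-3}\Big).\end{aligned}$$
These classes therefore contribute at most
$$(u_1u_2u_3)^3M\lesssim L^5N^{19/4}+L^{27/4}N^{35/8}.$$
The first term dominates, since $L\le N^{3/14}$. ∎

Put $\omega_t=1$ if $|X_t|\le N$, and $\omega_t=N^2/|X_t|^2$ otherwise. Define
$$\mathcal T_t=\sum_{\mathbf x\in X_t^4}\Pi(\mathbf x).$$

**Lemma 8.** $\sum_t\omega_t\mathcal T_t\lesssim\gamma N^7$.

*Proof.* Let $\Gamma(\mathbf x)$ be the set of common neighbours of $x_0,\dots,x_3$, and put
$$\Lambda(\mathbf x)=\sum_{y,y'\in\Gamma(\mathbf x)}\omega_{y'-y}\le|\Gamma(\mathbf x)|^2.$$
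Translating so that $y=0$ shows that $\sum_t\omega_t\mathcal T_t=\sum'\Pi\Lambda$. The same translation, followed by (4) and Lemma 6, gives
$$\sum{}'\Lambda^{3/2}\le\sum{}'\Lambda\,|\Gamma|=\sum_t\omega_t\|\deg_{X_t}\|_4^4\lesssim N^3\sum_t|X_t|^2\lesssim N^8 .$$
By Hölder's inequality and Lemma 7,
$$\sum{}'\Pi\Lambda\lesssim(L^5N^{19/4})^{1/3}(N^8)^{2/3}=L^{5/3}N^{-1/12}N^7.$$
Finally, $L^{5/3}N^{-1/12}=\theta^{-85/3+130/3}=\gamma$. ∎

## 4. A lower bound for quadruples, and the proof of Theorem 1

Define
$$B=\{n\in D:R(n)\ge\theta\},\qquad X_t'=\Big\{x\in X_t:\sum_{x'\in X_t}R_2(x-x')\le\gamma|X_t|\Big\}.$$
Let $m_t$ be the number of ordered pairs $x,x'\in X'_t$ with $x-x'\in B$.

**Lemma 9.** *If $X_t$ is nonempty, then*
$$\frac{\theta^3m_t^6}{|X_t|^8}\ll\mathcal T_t+\gamma|X_t|^2\sum_{x,x'\in X_t}R(x-x')^2+\gamma^3|X_t|^4.$$

*Proof.* Write $n=|X_t|$ and assume $m_t>0$. Consider the graph on $X_t'$ in which $x,x'$ are adjacent when $x-x'\in B$. It has $m_t/2$ edges. Repeatedly delete vertices of degree less than $\mu=m_t/(2n)$. This removes fewer than $m_t/2$ edges, so it leaves a nonempty set $Y$ inducing a graph of minimum degree at least $\mu$.

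We have $R(x-x')=\langle v_x,v_{x'}\rangle$ with $v_x=N^{-3/4}1_{x+D}$. Put $v=\sum_{x\in Y}v_x$. Since $R\ge0$ everywhere and $R\ge\theta$ on $B$,
$$\|v\|_2^2\ge\theta\mu|Y|.$$

For $x_0\in X_t'$, let $U(x_0)=X_t'\cap(x_0+B)$. Let $\lambda(x_0)$ be the largest eigenvalue of the Gram matrix $(R(x-x'))_{x,x'\in U(x_0)}$, or $0$ if $U(x_0)$ is empty. Then
$$\lambda(x_0)\|v\|_2^2\ge\sum_{x\in U(x_0)}\langle v_x,v\rangle^2 .$$
Each $x\in Y$ lies in at least $\mu$ of the sets $U(x_0)$. By Cauchy–Schwarz,
$$\sum_{x_0}\lambda(x_0)\ge\frac{\mu}{\|v\|_2^2}\sum_{x\in Y}\langle v_x,v\rangle^2\ge\frac{\mu\|v\|_2^2}{|Y|}\ge\theta\mu^2 .$$
Hölder's inequality now gives
$$\sum_{x_0}\lambda(x_0)^3\ge\theta^3\mu^6/n^2.\tag{8}$$

Let $A=A(x_0)$ be the matrix $(R_1(x-x'))_{x,x'\in U(x_0)}$. It differs from the Gram matrix by a nonnegative symmetric matrix with row sums at most $\gamma n$. That difference has operator norm at most $\gamma n$. So every eigenvalue of $A$ is at least $-\gamma n$, and the largest is at least $\lambda(x_0)-\gamma n$. It follows that
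$$\operatorname{tr}A^3\ge\max(\lambda(x_0)-\gamma n,0)^3-\gamma n\operatorname{tr}A^2,$$
and hence
$$\lambda(x_0)^3\le4\big(\operatorname{tr}A^3+\gamma n\operatorname{tr}A^2+\gamma^3n^3\big).$$

Now sum over $x_0$. Since $B\subset D$, we have $\sum_{x_0}\operatorname{tr}A(x_0)^3\le\mathcal T_t$. Also $\operatorname{tr}A^2\le\sum_{x,x'\in X_t}R(x-x')^2$. Comparison with (8) proves the lemma. ∎

*Proof of Theorem 1.* Sums over $t$ are restricted to nonempty $X_t$. Lemma 6 gives $\sum R^2\rho^2\lesssim N^5$. Multiply the inequality of Lemma 9 by $\omega_t$ and sum. Using $\omega_t|X_t|^2\le N^2$, Lemma 8 and (6), we obtain
$$\theta^3\sum_t\frac{\omega_tm_t^6}{|X_t|^8}\lesssim\gamma N^7+\gamma N^2\sum R^2\rho^2+\gamma^3N^2\sum\rho^2\lesssim\gamma N^7 .$$
Lemma 6 also gives
$$\sum_t\big(|X_t|^8/\omega_t\big)^{1/5}\le\sum_t\big(N^{3/5}|X_t|+N^{-2/5}|X_t|^2\big)\lesssim N^{23/5}.$$
By Hölder's inequality,
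$$\Big(\sum_tm_t\Big)^6\lesssim\theta^{-3}\gamma N^7\cdot N^{23}=\theta^{12}N^{30}.$$
Thus $\sum_tm_t\lesssim\theta^2N^5$.

By the definition of $X'_t$, the number of pairs in $X_t^2$ with an entry outside $X'_t$ is at most $2\gamma^{-1}\sum_{x,x'\in X_t}R_2(x-x')$. Since $R_2\le R^2/L$, identity (6) gives
$$\sum_{n\in B}\rho(n)^2\le\sum_tm_t+\frac2{\gamma L}\sum R^2\rho^2\lesssim\theta^2N^5 .$$
Therefore
$$\sum_{n\in D}\rho(n)\le\theta N^{3/2}|D|+\frac1{\theta N^{3/2}}\sum_{n\in B}\rho(n)^2\lesssim\theta N^{7/2}.$$
Finally, separating the terms in which some $n_i$ vanishes,
$$T_\varphi(N)=\sum_{n_1+n_2+n_3=0}r(n_1)r(n_2)r(n_3)\lesssim N^3+\sum_{n\in D}\rho(n)\lesssim N^{7/2-1/520}.\qquad∎$$

## 5. The asymptotic formulae

From now on $N=n^{1/3}$. For $k=2,3$, put $f_k(\alpha)=\sum_{1\le x\le n^{1/k}}e(\alpha x^k)$. For $\alpha=a/q+\beta$ with $(a,q)=1$, put
$$H=q(1+N^3|\beta|),\qquad f_k^*=q^{-1}S_k(q,a)\int_0^{n^{1/k}}e(\beta x^k)\,dx .$$
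The standard estimates [12, Theorems 4.1 and 4.2] give $S_k(q,a)\ll q^{1-1/k}$ and
$$f_k^*\ll(n/H)^{1/k},\qquad f_k-f_k^*\ll q^\varepsilon H^{1/2}.\tag{9}$$

Give the triples $(q,\,a\bmod q,\,\beta)$ counting measure in $q,a$ and Lebesgue measure in $\beta$. Those with $H\le Q$ have total measure $O(Q^2N^{-3})$.

For each $\alpha\in\mathbb R/\mathbb Z$, choose $a/q$ minimizing $H$, and call the minimum $H(\alpha)$. Dirichlet's theorem gives $H(\alpha)\le2N^{3/2}$. The set $\mathfrak M=\{H(\alpha)\le N^{6/5}\}$ is a disjoint union of arcs. On its complement $\mathfrak m$, (9) gives
$$|f_3|\lesssim H^{1/2}\ll N^{3/4},\qquad|f_2|\lesssim N^{3/2}H^{-1/2}.\tag{10}$$

The numbers $\nu_8(n)$ and $\nu(n)$ are the integrals of $f_3^8e(-n\alpha)$ and $f_2f_3^5e(-n\alpha)$. On $\mathfrak M$, replace each $f_k$ by $f_k^*$, and then extend to all triples $(q,a,\beta)$. This gives the stated main terms. By (9), a dyadic range $H\asymp Q$ contributes the following errors, up to a factor $N^\varepsilon$:

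| | Replacement, $Q\le N^{6/5}$ | Extension, $Q\ge N^{6/5}$ | Total |
|---|---|---|---|
| $\nu_8(n)$ | $N^4Q^{1/6}$ | $N^5Q^{-2/3}$ | $N^{21/5}$ |
| $\nu(n)$ | $N^2Q^{5/6}+N^{5/2}Q^{2/3}$ | $N^{7/2}Q^{-1/6}$ | $N^{33/10}$ |

Both totals are acceptable, so it remains to treat $\mathfrak m$.

*Proof of Theorem 2.* By (10) and Theorem 1,
$$\int_{\mathfrak m}|f_3|^8\lesssim N^{3/2}\int_0^1|f_3|^6\lesssim N^{5-1/520}=n^{5/3-1/1560}.\qquad∎$$

Theorem 3 needs a further saving on arcs of intermediate height. Put $\sigma=1/2080$ and $\mathfrak N(Q)=\{Q\le H(\alpha)<2Q\}$.

**Proposition 10.** *There is $\eta>0$ such that, for $N^{11/9}\le Q\le N^{3/2-2\sigma}$,*
$$\operatorname{meas}\{\alpha\in\mathfrak N(Q):|f_3(\alpha)|\ge Q^{1/2}N^{-\eta}\}\ll N^{2-\eta}Q^{-2}.$$

We prove this in Section 7.

*Proof of Theorem 3.* By (10), it suffices to find $\delta'>0$ such that
$$\int_{\mathfrak N(Q)}|f_3|^5\lesssim N^{2-\delta'}Q^{1/2}\qquad(N^{6/5}\le Q\le2N^{3/2}).$$
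Indeed, this gives $\int_{\mathfrak m}|f_2f_3^5|\lesssim N^{7/2-\delta'}$. We use $\int_0^1|f_3|^4\lesssim N^2$ and consider three ranges.

- If $Q\le N^{11/9}$, the integral is $\lesssim Q^{5/2}\cdot Q^2N^{-3}\le N^{17/9}Q^{1/2}$.
- If $N^{11/9}\le Q\le N^{3/2-2\sigma}$, Proposition 10 and (10) show that it is
$$\lesssim Q^{1/2}N^{-\eta}\int_0^1|f_3|^4+Q^{5/2}N^{2-\eta}Q^{-2}\lesssim N^{2-\eta}Q^{1/2}.$$
- If $Q\ge N^{3/2-2\sigma}$, Cauchy–Schwarz and Theorem 1 show that it is $\lesssim N^{11/4-2\sigma}\le N^{2-\sigma}Q^{1/2}$. ∎

## 6. Complete sums

For $(a,q)=1$, let
$$S(q,a,m)=\sum_{x\bmod q}e\big((ax^3+mx)/q\big).$$
This sum is real and factors by the Chinese remainder theorem. For $(u,q)=1$, with $\bar u$ the inverse of $u$ modulo $q$,
$$S(q,a\bar u^3,m)=S(q,a,um).\tag{11}$$
We use the classical bound
$$S(p^j,a,m)\ll p^{j/2}(p^j,m)^{1/4};\tag{12}$$
see Hooley [6]. It follows from Weil's bound, stationary phase, and the relation $S(p^j,a,p^2m)=p^2S(p^{j-3},a,m)$ for $j\ge3$.

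We also need the following result.

**Theorem A** (a case of [3, Proposition 1.6]). *Let $l\ge2$ be even. For each prime $p$ that is large in terms of $l$, and each $a_0\in\mathbb F_p^\times$, there is a variety in $\mathbb A^{2l}_{\mathbb F_p}$ of dimension at most $3l/2$ and degree $O_l(1)$ with the following property. For all $\mathbf v\in\mathbb F_p^{2l}$ outside it,*
$$\sum_{s\in\mathbb F_p^\times}\sum_{b\in\mathbb F_p}\ \prod_{i=1}^{2l}\frac{S(p,a_0,s(b+v_i))}{\sqrt p}\ll_lp .$$

The cited proposition applies to trace functions of weight zero sheaves of bounded complexity whose geometric monodromy is irreducible and non-solvable. Our function $m\mapsto-p^{-1/2}S(p,a_0,m)$ is the trace function of a rank two Airy sheaf. Its geometric monodromy group is $\mathrm{SL}_2$ for $p>7$, by Katz [9].

For $g\mid q$, define
$$K_{q,g}(a,m)=q^{-1/2}S(q,a,m)\,1_{\{(m,q)=g\}}.$$
By (12), $K_{q,g}\ll q^\varepsilon g^{1/4}$. Let $\mathcal C_{q,g}(\mathbf v)$ be the average of $\prod_{i=1}^{2l}K_{q,g}(a,b+v_i)$ over $a\in(\mathbb Z/q\mathbb Z)^\times$ and $b\in\mathbb Z/q\mathbb Z$. Write $\operatorname{rad}q$ for the product of the primes dividing $q$.

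**Lemma 11.** *Let $l\ge2$ be even. Let $\mathcal I$ be an interval containing at least $V\ge2$ integers, and suppose $q\le V^{l/4}$. The average of $|\mathcal C_{q,g}(\mathbf v)|$ over integer points $\mathbf v\in\mathcal I^{2l}$ is*
$$\ll_{l,\varepsilon}q^\varepsilon g^{l/2}/\operatorname{rad}q .$$

*Proof.* The quantity $\mathcal C_{q,g}$ is the product, over $p^j\,\|\,q$, of the local factors $\mathcal C_{p^j,g_p}$ with $g_p=(g,p^j)$. Each factor is $O(g_p^{l/2})$ by (12).

We claim that each factor is $O(g_p^{l/2}/p)$ unless $\mathbf v\bmod p$ lies on a variety $\mathcal E_p$ of dimension at most $3l/2$ and bounded degree. For bounded $p$ this is trivial. For large $p$ there are three cases.

*Case 1: $p\mid g$.* Only $b\equiv-v_1\pmod p$ contributes, and the claim follows.

*Case 2: $p\nmid g$ and $j=1$.* Dropping the conditions $p\nmid b+v_i$ changes the average by $O(1/p)$. Write $a=a_0\bar s^3$, where $a_0$ runs over at most three coset representatives. Then apply (11) and Theorem A.

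*Case 3: $p\nmid g$ and $j\ge2$.* Fix $b$ and expand the product as a sum over $x_1,\dots,x_{2l}$. Shift $a$ and the $x_i$ by multiples of $p^{j-1}$. This shows that the sum over $a$ vanishes unless the system
$$\sum_ix_i^3=0,\qquad3ax_i^2+b+v_i=0\quad(1\le i\le2l)$$
has a solution in $\mathbb F_p$ with $a\ne0$. In that event, $b\bmod p$ is a root of
$$\prod_{\text{signs}}\Big(\sum_{i=1}^{2l}\pm(T+v_i)^{3/2}\Big)\in\mathbb F_p[T].$$
This polynomial has bounded degree. It is nonzero if some $v_i$ differs from all the others modulo $p$, since $\sqrt{T+v_i}$ then lies outside the field generated over $\overline{\mathbb F}_p(T)$ by the other square roots. The remaining $\mathbf v$ lie on $O(1)$ linear spaces of dimension at most $l$. This proves the claim.

For $d\mid\operatorname{rad}q$, let $\pi(d)$ be the proportion of $\mathbf v\in\mathcal I^{2l}$ that lie on $\mathcal E_p$ for every $p\mid d$. The required average is
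$$\ll\frac{q^\varepsilon g^{l/2}}{\operatorname{rad}q}\sum_{d\mid\operatorname{rad}q}d\,\pi(d).$$

By the Schwartz–Zippel bound for varieties, $\mathcal E_p$ has $O(|A|^{3l/2})$ points in $A^{2l}$ for any $A\subset\mathbb F_p$. Hence $\pi(p)\ll V^{-l/2}$ for $p>V$. By the Chinese remainder theorem, $\pi(d)\ll q^\varepsilon d^{-l/2}$ for $d\le V$.

Any $d>V$ has either a prime factor exceeding $V$ or a divisor in $(V^{1/2},V]$. So for such $d$ we have $\pi(d)\ll q^\varepsilon V^{-l/4}$. In every case $d\,\pi(d)\ll q^\varepsilon$, and the lemma follows. ∎

## 7. Proof of Proposition 10

The argument is a Fourier dual form of the "shift by $uv$" method used in [4] and [3]. Put
$$V=N^\sigma,\qquad U=\frac Q{NV},\qquad l=8/\sigma .$$
Then $N^{1/5}\le U\le N^{1/2}$, $l$ is even, and $V^{l/4}=N^2$. Let $0<\eta<1/200$. Write $A\lessapprox B$ if $A\ll_\eta N^{C\eta}B$ for some constant $C$ independent of $\eta$.

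For $\alpha=a/q+\beta\in\mathfrak N(Q)$, put $Z=Q/q$. Then
$$q<2Q,\qquad Z\le1+N^3|\beta|<2Z.\tag{13}$$

### Step 1: Reductions

Split the range of $f_3$ into an initial segment of length $\asymp N^{1-3\eta}$ and $O(\log N)$ intervals $(P,2P]$ with $N^{1-3\eta}\le P\le N/2$. The initial sum has fourth moment $\lesssim N^{2-6\eta}$. It therefore exceeds $\frac12Q^{1/2}N^{-\eta}$ only on a set of measure $\lesssim N^{2-2\eta}Q^{-2}$, which we discard.

Fourier inversion gives $e(ax^3/q)=\sum_{g\mid q}\psi_{q,g}(a,x)$, where
$$\psi_{q,g}(a,x)=q^{-1/2}\sum_{m\bmod q}K_{q,g}(a,m)e(-mx/q).$$
Put $f_{P,g}=\sum_{P<x\le2P}\psi_{q,g}(a,x)e(\beta x^3)$. We claim that
$$|f_{P,g}|\lesssim g^{-3/4}Q^{1/2}+NQ^{-1/3}.\tag{14}$$

To see this, let $Z_P=1+P^3|\beta|$ and $\Sigma(m)=\sum_{P<x\le2P}e(\beta x^3-mx/q)$, where $|m|\le q/2$. The second derivative test gives $\Sigma(m)\ll Z_P^{1/2}+PZ_P^{-1/2}$. For $|m|>24qZ_P/P$, the Kusmin–Landau inequality gives $\Sigma(m)\ll q/|m|$. There are $\ll(q/g)\min(1,Z_P/P)$ remaining nonzero multiples of $g$. Hence
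$$\sum_{m\ne0,\ g\mid m}|\Sigma(m)|\lesssim(q/g)Z^{1/2},$$
which proves (14) for $g<q$. For $g=q$ only $m=0$ occurs, and
$$f_{P,q}\ll q^{-1/3}\big(Z^{1/2}+NZ^{-1/3}\big).$$
This also satisfies (14).

Since $NQ^{-1/3}\le Q^{1/2}N^{-1/54}$, the terms with $g>N^{2\eta}$ contribute $\lesssim Q^{1/2}N^{-3\eta/2}$ in total. So for each remaining $\alpha$ with $|f_3(\alpha)|\ge Q^{1/2}N^{-\eta}$, there are $P$ and $g\le N^{2\eta}$ such that
$$|f_{P,g}|\ge Q^{1/2}N^{-2\eta}.\tag{15}$$

Fix $P$ and $g$. Let $\mathcal B$ be the set of triples $(q,a,\beta)$ with $g\mid q$ that satisfy (13) and (15). We shall prove
$$\operatorname{meas}\mathcal B\lessapprox V/N.\tag{16}$$
There are $\lessapprox1$ choices of $(P,g)$, and $V/N\le N^{2-3\sigma}Q^{-2}$. So (16) implies the proposition when $\eta$ is small enough.

### Step 2: A high moment of a longer sum

Fix a smooth function $w$ supported in $[1/2,5]$ and equal to $1$ on $[1,4]$. Put $Y=UP$ and
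$$F(q,a,\beta',\xi)=\sum_yw(y/Y)\,\psi_{q,g}(a,y)\,e(\beta'y^3+\xi y).$$
We restrict $\beta'$ to the set
$$J_q=\{\beta':Z/8\le1+(UN)^3|\beta'|\le2Z\},$$
which has measure $O(Z(UN)^{-3})$.

Write $\xi=(b+\zeta)/q$ with $b\in\mathbb Z$ and $0\le\zeta<1$, and put $z=\beta'Y^3$. Poisson summation gives
$$F=\frac Y{\sqrt q}\sum_{v\in\mathbb Z}K_{q,g}(a,b+v)\,I\big((v-\zeta)Y/q\big),\qquad I(y)=\int w(x)e(zx^3-yx)\,dx .$$

Here $N^{-9\eta}Z\ll1+|z|\ll Z$, so the second derivative test gives $|I(y)|\lessapprox Z^{-1/2}$. If $|v|>VN^{4\eta}$, the argument $y$ of $I$ satisfies $|y|\gg ZN^\eta$. Integration by parts then gives $I(y)\ll_A|y|^{-A}$ for every $A$. Thus
$$F=\frac{Q^{1/2}}V\sum_{|v|\le VN^{4\eta}}c_v\,K_{q,g}(a,b+v)+O(1),$$
where $|c_v|\lessapprox1$ and $c_v$ does not depend on $a$ or $b$.

In particular, $|F|\lessapprox Q^{1/2}$. Expand the $2l$-th power, average over $a$ and $b$, and apply Lemma 11. Integrating over $\zeta$ gives
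$$\sum_{\substack{a\bmod q\\(a,q)=1}}\int_0^1|F(q,a,\beta',\xi)|^{2l}d\xi\lessapprox\frac{qQ^l}{\operatorname{rad}q}.\tag{17}$$

### Step 3: Amplification

Let $(q,a,\beta)\in\mathcal B$, and let $u\in(U,2U]$ be a prime not dividing $q$. There are $\gg U/\log N$ such primes. We have $\beta u^{-3}\in J_q$, and (11) gives $\psi_{q,g}(a,x)=\psi_{q,g}(a\bar u^3,ux)$. By orthogonality,
$$f_{P,g}=\int_0^1F(q,a\bar u^3,\beta u^{-3},\xi)\sum_{P<x\le2P}e(-ux\xi)\,d\xi .$$

Let $\|\xi\|$ be the distance from $\xi$ to the nearest integer, and put $\kappa(\xi)=\min(N,\|\xi\|^{-1})$. The inner sum is $O(\kappa(u\xi))$, and $\int_0^1\kappa(u\xi)\,d\xi\ll\log N$. The range $\|\xi\|\le1/U$ contributes $\lessapprox Q^{1/2}/U$. For small $\eta$ this is negligible compared with (15). So Hölder's inequality gives
$$Q^l\lessapprox\int_{\|\xi\|>1/U}|F(q,a\bar u^3,\beta u^{-3},\xi)|^{2l}\kappa(u\xi)\,d\xi .\tag{18}$$

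If $\|\xi\|>1/U$, at most one prime $u\in(U,2U]$ has $\|u\xi\|<1/(4U)$. Indeed, suppose that distinct primes $u,u'$ have this property, with nearest integers $j,j'$. Then $|ju'-j'u|<1$, so $j/u=j'/u'$ is an integer. This forces $\|\xi\|<1/U$, a contradiction. Hence
$$\sum_u\kappa(u\xi)\ll N+U^2\ll N\qquad(\|\xi\|>1/U).$$

Sum (18) over $u$ and integrate over $\mathcal B$. For each $u$, substitute $a'=a\bar u^3$ and $\beta'=\beta u^{-3}$. The first substitution permutes the reduced residues, and the second has Jacobian $O(U^3)$. By (17),
$$UQ^l\operatorname{meas}\mathcal B\lessapprox U^3N\sum_{q<2Q}\frac{Q/q}{(UN)^3}\cdot\frac{qQ^l}{\operatorname{rad}q}\lessapprox\frac{Q^{l+1}}{N^2}.$$
In the last step we used $\sum_{q<2Q}1/\operatorname{rad}q\ll Q^\varepsilon$. This holds because the Euler product for $\sum_qq^{-\varepsilon}/\operatorname{rad}q$ converges.

Therefore $\operatorname{meas}\mathcal B\lessapprox Q/(UN^2)=V/N$. This proves (16), and completes the proofs of Proposition 10 and Theorem 3. ∎
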